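\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{fact}[thm]{Fact}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}^+}
\newcommand{\Ainf}{\mathbb{A}_{\mathrm{inf}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ord}{\operatorname{ord}_p}

\begin{document}

\title{The Limits of the Lefschetz Range for Classifying Stacks}
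\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lefschetz hyperplane theorem for stacks implies that every class in the $k$-th integral homology of a finite group is carried by a smooth projective variety of dimension $k$. Topology alone would allow dimension $k/2$. We prove that the Lefschetz bound is optimal to within one: for every prime $p$ and every $k\geq 2$, some finite $p$-group has a class of degree $k$ that is carried by no compact complex algebraic variety of dimension at most $k-2$. The reason is a restriction on the mod $p$ cohomology ring of every compact variety. If $X$ has dimension $n$, $p>n+s+1$, and a product of $n+s$ classes in $H^1(X;\FF_p)$ is nonzero, then the algebra generated by $H^1(X;\Fb)$ surjects onto an exterior algebra on $s$ generators. The proof uses integral $p$-adic Hodge theory and needs no hypothesis on singularities or on reduction modulo $p$.
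\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $W$ a large representation of $G$. Halpern-Leistner \cite{HL} showed that the Lefschetz hyperplane theorem holds for the homotopy groups of smooth Deligne--Mumford stacks. Applied repeatedly to $[\PP(W)/G]$, it gives a smooth projective variety of any dimension $k$ with a $k$-connected map to $BG\times\CP^\infty$. These are the Godeaux--Serre varieties \cite{Serre, AH}, the standard source of torsion phenomena in algebraic geometry.

Say that a compact variety $X$ \emph{carries} $\gamma\in H_k(G;\ZZ)$ if $\gamma$ lies in the image of $H_k(X;\ZZ)$ under some continuous map $X\to BG$.\footnote{A compact variety is a reduced proper scheme over $\CC$. It may be singular, reducible or disconnected. Dimensions of varieties are complex dimensions.} By the hyperplane theorem every class of degree $k$ is carried in dimension $k$. This uses only the lower half of the homology of $X$, and one can ask whether the upper half is equally flexible. Ordinary Hodge theory does not see the question, since the classes are torsion. We show that the upper half is not flexible.

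\begin{quote}
\emph{For every prime $p$ and every $k\geq 2$ there is a finite $p$-group with an integral homology class of degree $k$ that is carried by no compact variety of dimension at most $k-2$.}
\end{quote}

So no construction that works for all finite groups can improve on the hyperplane theorem by more than one dimension. We do not decide whether dimension $k-1$ always suffices. The obstruction is a general property of the topology of varieties.

\begin{quote}
\emph{Let $X$ be a compact variety of dimension $n$, let $s\geq1$, and let $p>n+s+1$. If some product of $n+s$ classes in $H^1(X;\FF_p)$ is nonzero, then the subalgebra of $H^*(X;\Fb)$ generated by $H^1$ surjects onto an exterior algebra on $s$ generators.}
\end{quote}

There is a version with $\ZZ/p^\mu$ coefficients that holds for all primes, up to a power of $p$ depending only on $p$ and the length of the product.

With complex coefficients, restrictions of this kind go back to Castelnuovo and de Franchis; see Catanese \cite{Cat}, and Siu \cite{Siu} and Carlson--Toledo \cite{CT} for the nonabelian theory. One evaluates holomorphic one-forms at a point and observes that they satisfy the same relations as their cohomology classes. We use that idea with $p$-adic one-forms.

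The use of $p$-adic Hodge theory to study the mod $p$ cohomology of complex varieties is due to Bloch--Esnault \cite{BE}, and was developed by Farb--Kisin--Wolfson \cite{FKW}. Under good reduction hypotheses they show that certain classes survive at the generic point. Those hypotheses are not available here, because $p$ is fixed and $X$ is arbitrary. Our method is closer to the vanishing theorems for completed cohomology of Scholze \cite{Sch15} and He \cite{He}. We take from them the combination of the primitive comparison theorem with the cohomological dimension of the underlying space, and from He the use of differentials of valuation rings at each point. Their theorems concern infinite towers in which all differentials become $p$-divisible. In our setting there is no tower, and only the higher wedge products of certain differentials vanish.

In Section \ref{sec_groups} we construct the groups and prove the first statement, assuming a vanishing theorem for cup products. We deduce that torsion classes on projective manifolds can have coniveau within one of the minimum, for reasons that depend only on the homotopy type.

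In Section \ref{sec_padic} we prove the vanishing theorem. In Section \ref{sec_ring} we deduce the second statement and give examples. The passage from pointwise information about one-forms to a global product rests on a lemma about complexes of sheaves, which is proved in Appendix \ref{app}.

\section{Classes that need large varieties} \label{sec_groups}

We begin with the known upper bound.

\begin{prop}[\cite{Serre, AH}] \label{prop_GS}
For every finite group $G$ and every $N\geq 1$ there is a smooth projective variety $Y$ of dimension $N$ with an $N$-connected map $Y\to BG\times\CP^\infty$. In particular every class in $H_k(G;\ZZ)$ is carried in dimension $k$.
\end{prop}

\begin{proof}
Let $W$ be a large multiple of the regular representation. Then the map from $[\PP(W)/G]=[(W-0)/(G\times\CC^*)]$ to $BG\times\CP^\infty$ is $N$-connected, and the points with nontrivial stabilizer have codimension greater than $N$. Cut by general hyperplanes of the coarse space until the dimension is $N$. Each section is smooth by Bertini's theorem, and the last one is a variety. The inclusion of a section into a stack of dimension $l$ is $(l-1)$-connected by \cite{HL}, and $l\geq N+1$ at every step.
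\end{proof}

Fix a prime $p$ and let $q$ be a power of $p$. Let $x_1,\dots,x_m$ be the coordinate functions on $\ZZ^m$, and let $v_1,\dots,v_m\in H^1(X;\ZZ/q)$. For $I=\{i_1<\dots<i_s\}$ write $x_I=x_{i_1}\wedge\dots\wedge x_{i_s}$ and $v_I=v_{i_1}\cdots v_{i_s}$.

\begin{defn}
A \emph{relation} of degree $s$ is an integral $s$-form $\sum c_Ix_I$ such that $\sum c_Iv_I=0$. An $s$-dimensional subspace of $\Fb^{\,m}$ is \emph{isotropic} if every relation of degree $s$ restricts to zero on it.
\end{defn}

Put
\begin{equation} \label{eq_c}
c(k)=k\cdot\ord(k!)+\left\lfloor \frac{k}{p-1}\right\rfloor ,
\end{equation}
so that $c(k)=0$ for $p>k+1$. We will use the case $s=2$ of Theorem \ref{thm_vanishing} below: \emph{if $X$ is a compact variety of dimension at most $k-2$ and there is no isotropic plane, then $p^{c(k)}v_I=0$ whenever $|I|=k$.}

We therefore look for quadratic relations that rule out isotropic planes but leave room for long products. Fix $k\geq2$, put $m=2k^2$, and define
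$$r_l=\sum_{i<j,\ i+j=l}x_i\wedge x_j \qquad (3\leq l\leq 2m-1).$$

\begin{claim} \label{claim_plane}
There is no plane in $\Fb^{\,m}$ on which all the $r_l$ vanish.
\end{claim}

\begin{proof}
Choose an echelon basis $a,a'$ of the plane, with leading entries $a_i=1$ and $a'_j=1$, where $i<j$. For $i'<j'$ the minor $a_{i'}a'_{j'}-a_{j'}a'_{i'}$ vanishes if $i'<i$ or $j'<j$, and it equals $1$ for $(i',j')=(i,j)$. Hence $r_{i+j}(a,a')=1$.
\end{proof}

Let $\Gamma$ be the set $\ZZ^m\times\ZZ^{2m-3}$ with the group law
$$(a,b)(a',b')=(a+a',\,b+b'+\beta(a,a')),\qquad \beta_l(a,a')=\sum_{i<j,\ i+j=l}a_ia'_j.$$
This is the central extension of $\ZZ^m$ with class $(r_l)$. Let $G_q$ be the finite quotient of $\Gamma$ defined by the same formulas over $\ZZ/q$. The $x_i$ define classes in $H^1(\Gamma;\ZZ)$ and in $H^1(G_q;\ZZ/q)$. On $G_q$ the cocycle $\beta_l$ is the coboundary of $-b_l$, so
\begin{equation} \label{eq_rel}
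\sum_{i<j,\ i+j=l}x_ix_j=0\quad\text{in }H^2(G_q;\ZZ/q).
\end{equation}

\begin{claim} \label{claim_class}
There are $\gamma\in H_k(\Gamma;\ZZ)$ and $I$ with $|I|=k$ such that $d=\langle x_I,\gamma\rangle$ is nonzero. If $p>k+1$, we can arrange that $p\nmid d$.
\end{claim}

\begin{proof}
The degree $k$ part of the ideal $(r_l)$ in the exterior algebra is spanned by $(2m-3)\binom{m}{k-2}$ elements, while
$$\binom mk\Big/\binom m{k-2}=\frac{(m-k+2)(m-k+1)}{k(k-1)}>\frac{k(2k-1)^2}{k-1}>4k^2=2m.$$
So some primitive vector $\phi\in\Lambda^k\ZZ^m=H_k(\ZZ^m;\ZZ)$ annihilates it. Choose $I$ with $p\nmid\langle x_I,\phi\rangle$.

The spectral sequence of the central extension has $E^2_{i,j}=\Lambda^i\ZZ^m\otimes\Lambda^j\ZZ^{2m-3}$. Up to sign, the components of $d^2\phi$ are the contractions of $\phi$ with the $r_l$, which vanish. For an integer $t\geq2$, the endomorphism $(a,b)\mapsto(ta,t^2b)$ of $\Gamma$ acts on $E^2_{i,j}$ by $t^{i+2j}$. Hence $d^j:E^j_{k,0}\to E^j_{k-j,j-1}$ is killed by $t^k(t^{j-2}-1)$. It follows that $D\phi$ lifts to a class $\gamma\in H_k(\Gamma;\ZZ)$, where
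$$D=\prod_{j=3}^k t^k(t^{j-2}-1)\neq0.$$
If $p>k+1$, take $t$ to be a primitive root modulo $p$. Then $p\nmid D$.
\end{proof}

Together with Theorem \ref{thm_vanishing}, these claims give the main theorem.

\begin{thm} \label{thm_main}
For every prime $p$ and every $k\geq2$ there are a finite $p$-group $G$ of nilpotency class two and a class in $H_k(G;\ZZ)$ that is carried by no compact variety of dimension at most $k-2$.

If $p>k+1$, one can take $G$ of order $p^{6k^2-3}$, and there is a nonzero class in $H^k(G;\FF_p)$ whose pullback to every such variety, under every map to $BG$, is zero.
\end{thm}

\begin{proof}
Take $\gamma$, $I$ and $d$ from Claim \ref{claim_class}, and choose $q$ not dividing $p^{c(k)}d$. Let $\gamma_q$ be the image of $\gamma$ in $H_k(G_q;\ZZ)$. Let $f:X\to BG_q$ be any map from a compact variety of dimension at most $k-2$, and put $v_i=f^*x_i$.

By \eqref{eq_rel} the $r_l$ are relations, so by Claim \ref{claim_plane} there is no isotropic plane. Thus $p^{c(k)}v_I=0$. If $\gamma_q=f_*\eta$, then in $\ZZ/q$ we would have
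$$p^{c(k)}d=\langle p^{c(k)}x_I,\gamma_q\rangle=\langle p^{c(k)}v_I,\eta\rangle=0,$$
contrary to the choice of $q$.

If $p>k+1$, then $c(k)=0$ and $p\nmid d$, so we can take $q=p$. The group $G_p$ has order $p^{3m-3}$, and $x_I$ is the required cohomology class.
\end{proof}

\begin{rem} \label{rem_bordism}
The first assertion used only that $d\neq0$. Some nonzero multiple of $\gamma$ comes from the complex bordism of $B\Gamma$. After increasing $q$, we may therefore assume that the homology class in the theorem is represented by a closed stably complex manifold.
\end{rem}

\subsection{Coniveau of torsion classes}

Let $Y$ be a smooth projective variety of dimension $N$. A class in $H^{2N-k}(Y;\ZZ)\cong H_k(Y;\ZZ)$ has coniveau at least $j$ if it comes from the homology of a closed subvariety of codimension at least $j$. By the hyperplane theorem every class has coniveau at least $N-k$. For a torsion class, Hodge theory places no obstacle in the way of the maximal value $N-\lceil k/2\rceil$.

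\begin{cor}
Let $p$ be a prime and $N>k\geq2$. There are a smooth projective variety $Y$ of dimension $N$ and a $p$-primary torsion class $\alpha\in H^{2N-k}(Y;\ZZ)$ that lifts to complex cobordism and has coniveau at most $N-k+1$. The same bound holds for the pullback of $\alpha$ under any homotopy equivalence $Y'\to Y$ from a smooth projective variety.
\end{cor}

\begin{proof}
Take $G$ and its class as in Remark \ref{rem_bordism}, and $Y$ as in Proposition \ref{prop_GS}. Since $k<N$, the map $Y\to BG\times\CP^\infty$ is an isomorphism on $H_k$ and on complex bordism in degree $k$. Let $\alpha$ be Poincar\'e dual to the class of $Y$ that corresponds to the given class on $BG\times\{\mathrm{pt}\}$. If $\alpha$ or its pullback had coniveau at least $N-k+2$, a subvariety of dimension at most $k-2$ would carry the given class.
\end{proof}

For $k=2j\geq4$, the class $\alpha$ is an integral Hodge class that escapes the topological obstructions of Atiyah--Hirzebruch and Totaro \cite{AH, Tot}. An algebraic class would be supported in dimension $j$, and this one is not even supported in dimension $2j-2$.

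\section{$p$-adic Hodge theory of cup products} \label{sec_padic}

We now prove the vanishing theorem. Let $X$ be a compact variety of dimension at most $n$, and let $q=p^\mu$. Choose an isomorphism of fields $\CC\cong C$, where $C=\CC_p$, and regard $X$ as a proper scheme over $C$. Let $\cX$ be the associated adic space and $|\cX|$ its topological space, with the sheaves $\OO^+\subset\OO$.

Fix a compatible system $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ of primitive roots of unity, and use it to trivialize all Tate twists. Put
$$\rho=\zeta_p-1,\qquad \xi=\frac{[\epsilon]-1}{[\epsilon^{1/p}]-1}\in A_{\mathrm{inf}}(\OO_C),$$
so that $\ord(\rho)=1/(p-1)$. Let $\nu$ be the projection from the pro-\'etale site of $\cX$ \cite{Sch13} to $|\cX|$, and put
$$\cR=R\nu_*(\hO/q),\qquad \cA=\cH^0(\cR).$$
Then $\cA$ is a sheaf of $\OO^+/q$-algebras, and the cup product makes $\cR$ a commutative ring object in $D(\cA)$. By the comparison theorems of Artin and Huber \cite{Hub}, the singular, \'etale and pro-\'etale cohomology rings with $\ZZ/q$ coefficients agree, and we write $H^*(X;\ZZ/q)$ for each of them.

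We use the following results.

\begin{fact}[Primitive comparison] \label{fact_prim}
The kernel and cokernel of the natural map $H^k(X;\ZZ/q)\otimes_{\ZZ_p}\OO_C\to H^k(|\cX|,\cR)$ are killed by the maximal ideal of $\OO_C$.
\end{fact}

For $q=p$ this is due to Faltings and Scholze; see \cite[Theorem 5.1]{Sch13} for smooth $X$ and \cite[Theorem 3.17]{SchS} in general. The case of $q=p^\mu$ follows by the five lemma.

\begin{fact}[{\cite[\S1.8]{Hub}, \cite{Schei}}] \label{fact_cd}
The space $|\cX|$ is spectral of Krull dimension at most $n$, and $H^a(|\cX|,-)$ vanishes on all abelian sheaves for $a>n$.
\end{fact}

\begin{fact}[{\cite[\S\S4, 6]{Sch13}}] \label{fact_ainf}
On the pro-\'etale site, $\hO$ has no $p$-torsion and the sequence $0\to\Ainf\xrightarrow{\xi}\Ainf\xrightarrow{\theta}\hO\to0$ is exact.
\end{fact}

For $y\in|\cX|$ let $K_y$ be the residue field of the local ring $\OO_y$, and let $K_y^+$ be its valuation ring. The valuation may have rank greater than one.

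\begin{fact}[Gabber--Ramero {\cite[\S6.5]{GR}}] \label{fact_flat}
The $K_y^+$-module $\Omega_{K_y^+/\OO_C}$ is torsion free, hence flat.
\end{fact}

This can also be read off from \cite[Theorem A]{Bou}, by which the cotangent complex of $K_y^+$ over $\OO_C$ is concentrated in degree $0$ modulo $p$. That excludes $p$-torsion, and every nonzero element of $K_y^+$ divides a power of $p$.

\begin{fact}[Norm residue theorem \cite{MS, Voe}] \label{fact_BK}
For every field $K\supset C$, cup products of Kummer classes give an isomorphism $K^M_s(K)/q\cong H^s(K;\ZZ/q)$.
\end{fact}

Theorem \ref{thm_main} needs only the case $s=2$, which is the theorem of Merkurjev and Suslin.

The proof has three steps. We map integral one-forms to $\cH^1(\cR)$, we attach a one-form to each class in $H^1(X;\ZZ/q)$, and we show that long wedge products of these forms vanish. Let $\Omega=\Omega_{\OO^+/\OO_C}$ be the sheaf of (uncompleted) K\"ahler differentials on $|\cX|$. For a local section $g$ of $\OO^\times$, let $\kappa(g)$ be the image of its Kummer class in $\cH^1(\cR)$. The first step is a form of a construction of Fontaine and Faltings.

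\begin{lem} \label{lem_h}
There is an $\OO^+$-linear map $h:\Omega/q\to\cH^1(\cR)$ such that $h(dg)=\rho\, g\,\kappa(g)$ for every local section $g$ of $\OO^+\cap\OO^\times$.
\end{lem}

\begin{proof}
By Fact \ref{fact_ainf} we have a square-zero extension of sheaves of rings
$$0\to\hO/q\xrightarrow{\xi}\Ainf/(\xi^2,q)\to\hO/q\to0.$$
Its connecting map $\partial:\cA\to\cH^1(\cR)$ is computed by lifting a section on a cover and taking the difference of the two pullbacks of the lift. A product of lifts is a lift of the product, so $\partial$ is a derivation. It kills $\OO_C$, whose elements lift to $A_{\mathrm{inf}}(\OO_C)$. Its restriction to $\OO^+$ therefore defines $h$, with $h(dg)=\partial g$.

Let $g$ be a section of $\OO^+\cap\OO^\times$ on $U$, and let $\widetilde U\to U$ be the pro-\'etale cover that extracts all $p$-power roots of $g$. The Teichm\"uller representative $[g^\flat]$ of this system of roots lifts $g$. On $\widetilde U\times_U\widetilde U$ the two pullbacks of $g^\flat$ differ by a compatible system of roots of unity. Write it as $\epsilon^t e^q$, where $e=(1,e_1,e_2,\dots)$ is another such system and $t$ is a locally constant integer. Then $t$ modulo $q$ is the Kummer cocycle of $g$.

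Since $\theta([e])=1$, we have $[e]^q\equiv1$ modulo $(\xi^2,q)$. Also $[\epsilon]=1+\xi([\epsilon^{1/p}]-1)$ and $\theta([\epsilon^{1/p}]-1)=\rho$. Hence the difference of the two pullbacks of $[g^\flat]$ is
$$([\epsilon]^t[e]^q-1)[g^\flat]=\xi\cdot t\rho g \quad\text{in }\Ainf/(\xi^2,q). \qedhere$$
\end{proof}

The stalk $\OO_y^+$ is the preimage of $K_y^+$ in $\OO_y$. The kernel of $\OO^+_y\to K_y^+$ is the maximal ideal of $\OO_y$, which is a $C$-vector space. So $\OO_y^+/q=K_y^+/q$, and
\begin{equation} \label{eq_stalk}
(\Omega/q)_y=\Omega_{K_y^+/\OO_C}/q .
\end{equation}
By Fact \ref{fact_flat} the exterior powers of $\Omega_{K_y^+/\OO_C}$ are flat, so they embed in those of $\Omega_{K_y/C}$.

A logarithmic form $df/f$ need not be integral, but it fails by an arbitrarily small amount. Fix a nonzero $\varpi$ in the maximal ideal of $\OO_C$. For $f\in K_y^\times$ there is $\lambda\in C^\times$ such that $g=\lambda f$ satisfies
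\begin{equation} \label{eq_scale}
|\varpi|\leq|g|\leq1 .
\end{equation}
Indeed $|C^\times|$ is dense in the positive reals, so we can make both inequalities strict for the rank one valuation associated with $y$, and they then hold for $y$. It follows that
$$\varpi\,\frac{df}f=\frac\varpi g\,dg\ \in\ \Omega_{K_y^+/\OO_C}.$$

\begin{lem} \label{lem_omega}
For each $v\in H^1(X;\ZZ/q)$ there is a global section $\omega(v)$ of $\Omega/q$ with the following properties.
\begin{enumerate}
\item If $v$ restricts on $\operatorname{Spec}K_y$ to the Kummer class of $f\in K_y^\times$, then the germ of $\omega(v)$ at $y$ is $\varpi\,df/f$ modulo $q$.
\item $h(\omega(v))$ is the image of $\varpi\rho\, v\in H^1(|\cX|,\cR)$ in $\cH^1(\cR)$.
\end{enumerate}
\end{lem}

\begin{proof}
The germ in (1) is well defined, since multiplying $f$ by $u^q$ changes it by $q\cdot\varpi\,du/u$. Zariski locally on $X$, the class $v$ is the Kummer class of a unit $f$. Near a given point of $\cX$ choose $g=\lambda f$ satisfying the open condition \eqref{eq_scale}. There $(\varpi/g)\,dg$ is a section of $\Omega$ with the prescribed germs modulo $q$, so these sections glue in $\Omega/q$. Since $\kappa(g)=\kappa(f)$, Lemma \ref{lem_h} gives $h((\varpi/g)\,dg)=\varpi\rho\,\kappa(f)$.
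\end{proof}

\begin{lem} \label{lem_wedge}
Let $v_1,\dots,v_m\in H^1(X;\ZZ/q)$ admit no isotropic subspace of dimension $s$. Then every wedge product of $s$ of the forms $\omega(v_i)$ vanishes in $\Lambda^s(\Omega/q)$.
\end{lem}

\begin{proof}
We check this at a point $y$. Write $K=K_y$ and $P=\Omega_{K^+/\OO_C}$. Represent $v_i$ by $f_i\in K^\times$, put $\omega_i=\varpi\,df_i/f_i\in P$, and write $\omega_I$ for the wedge products.

Let $\sum c_Ix_I$ be a relation of degree $s$. By Fact \ref{fact_BK}, the element $\sum c_I\{f_{i_1},\dots,f_{i_s}\}$ lies in $qK_s^M(K)$. The homomorphism
$$K_s^M(K)\to\Lambda^s\Omega_{K/C},\qquad \{g_1,\dots,g_s\}\mapsto\varpi\frac{dg_1}{g_1}\wedge\dots\wedge\varpi\frac{dg_s}{g_s}$$
takes values in $\Lambda^sP$. Therefore
\begin{equation} \label{eq_cong}
\sum c_I\omega_I\in q\Lambda^sP .
\end{equation}
The relations of degree $s$ form a finitely generated group, and $P$ is the filtered union of its finitely generated submodules, which are free. So we may replace $P$ by a free submodule of finite rank that contains the $\omega_i$ and in which \eqref{eq_cong} holds for all relations.

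Choose a basis of $P$, and fix one element of the induced basis of $\Lambda^sP$. Let $a_I\in K^+$ be its coefficient in $\omega_I$. We must show that $q$ divides every $a_I$, and we may assume that they are not all zero. The $a_I$ are the maximal minors of an $s\times m$ matrix, so they satisfy the Pl\"ucker equations.

Let $a$ be one of them with the largest absolute value. The reductions of the $a_I/a$ are the Pl\"ucker coordinates of an $s$-dimensional subspace over the residue field of $K^+$, which has characteristic $p$. The relations have no common zero on the Grassmannian over $\Fb$, hence none over any field of characteristic $p$. So $\sum c_Ia_I/a$ is a unit for some relation. Now \eqref{eq_cong} gives $a\in qK^+$, and hence $a_I\in qK^+$ for all $I$.
\end{proof}

We can now state and prove the theorem used in Section \ref{sec_groups}. The constant $c(k)$ of \eqref{eq_c} does not depend on $X$ or on $\mu$.

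\begin{thm} \label{thm_vanishing}
Let $X$ be a compact variety of dimension at most $n$, let $q=p^\mu$, and let $s\geq1$. Suppose that $v_1,\dots,v_m\in H^1(X;\ZZ/q)$ admit no isotropic subspace of dimension $s$. Then for $k\geq n+s$, every product of $k$ of the $v_i$ is killed by $p^{c(k)}$. In particular it is zero if $p>k+1$.
\end{thm}

\begin{proof}
Let $a=v_{i_1}\cdots v_{i_k}$. The $\cA$-module $F=\Omega\otimes_{\OO^+}\cA$ is flat by \eqref{eq_stalk} and Fact \ref{fact_flat}, and $h$ extends to an $\cA$-linear map $F\to\cH^1(\cR)$. By Fact \ref{fact_cd} and Lemmas \ref{lem_omega} and \ref{lem_wedge}, Proposition \ref{prop_nilp} applies to the classes $u_j=\varpi\rho\,v_{i_j}$ and the forms $\omega(v_{i_j})$. Thus $(k!)^{n+1}(\varpi\rho)^ka$ vanishes in $H^k(|\cX|,\cR)$. By Fact \ref{fact_prim},
$$a\otimes(k!)^{n+1}\rho^k\varpi^{k+1}=0\quad\text{in }H^k(X;\ZZ/q)\otimes_{\ZZ_p}\OO_C .$$
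Let $p^t$ be the order of $a$. Since $\OO_C$ is flat over $\ZZ_p$, the annihilator of $a\otimes1$ is $p^t\OO_C$. Hence
$$t\leq(n+1)\ord(k!)+\frac k{p-1}+(k+1)\ord(\varpi).$$
Here $t$ is an integer, $n+1\leq k$, and $\ord(\varpi)$ can be taken arbitrarily small. So $t\leq c(k)$.
\end{proof}

\section{A mod $p$ theorem of Castelnuovo--de Franchis type} \label{sec_ring}

For large primes, Theorem \ref{thm_vanishing} has an intrinsic formulation.

\begin{thm} \label{thm_ring}
Let $X$ be a compact variety of dimension $n$, let $s\geq1$, and let $p>n+s+1$. Let $A\subset H^*(X;\FF_p)$ be a subalgebra generated by classes of degree one. If $A^{n+s}\neq0$, then there is a surjection of graded algebras from $A\otimes\Fb$ onto the exterior algebra on $s$ generators of degree one.
\end{thm}

\begin{proof}
Choose a basis $v_1,\dots,v_m$ of $A^1$. Since $p$ is odd, $A=\Lambda(x_1,\dots,x_m)/J$, where $J^s$ consists of the reductions of the relations of degree $s$. By Theorem \ref{thm_vanishing} there is an isotropic subspace $W$ of dimension $s$.

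The image of $J\otimes\Fb$ in $\Lambda(W^*)$ is a graded ideal that vanishes in the top degree $s$. Every nonzero graded ideal of $\Lambda(W^*)$ contains $\Lambda^s(W^*)$, so this image is zero. Restriction to $W$ therefore gives the surjection.
\end{proof}

\begin{ex}
The number of generators cannot be increased in general. Let $X$ be a product of $n$ curves of genus at least two, let $p>2n+1$, and let $A=H^*(X;\FF_p)$. The theorem applies with $s=n$. The annihilator of the quadratic relations of one curve is spanned by its symplectic bivector, which is not decomposable. So the $H^1$ of each curve has image of dimension at most one in any exterior algebra quotient, and no such quotient has $n+1$ generators.
\end{ex}

\begin{ex}
The dimension of $X$ must enter the statement, unlike in characteristic zero. Suppose that classes in $H^1(X;\CC)$ on a compact K\"ahler manifold admit no isotropic plane over $\CC$. Their $(1,0)$-parts are then pointwise proportional, as are their $(0,1)$-parts, so all triple products vanish. Modulo $p>k+1$, on the other hand, the $k$-dimensional variety of Proposition \ref{prop_GS} for the group $G_p$ has classes with no isotropic plane and a nonzero product of length $k$.

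Thus, for $n\geq2$ and $p>n+3$, the greatest length of a nonzero product of classes in $H^1(X;\FF_p)$ with no isotropic plane, over all compact varieties $X$ of dimension $n$, is either $n$ or $n+1$.
\end{ex}

\begin{ex}
Let $\mathfrak X$ be a proper Deligne--Mumford stack whose coarse space is a variety and whose stabilizers have order prime to $p$. It has the same $\ZZ/q$-cohomology as its coarse space. Since we have allowed singularities, Theorems \ref{thm_vanishing} and \ref{thm_ring} hold for $\mathfrak X$. The zero-dimensional stack $BG_p$ shows that the condition on stabilizers cannot be dropped.
\end{ex}

\appendix
\section{Nilpotence of products in a complex of sheaves} \label{app}

If all wedge products of $s$ of our one-forms vanish, one expects any product of the corresponding classes to involve only cohomology sheaves in degrees below $s$. The multiplicativity of the Leray spectral sequence does not show this, since it controls only the leading term of a product. We use the action of the symmetric group instead.

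Let $(Y,\cA)$ be a ringed space on which every abelian sheaf has vanishing cohomology above degree $n$. Let $\cR\in D^{\geq0}(\cA)$ be a commutative ring object whose unit identifies $\cA$ with $\cH^0(\cR)$. Let $F$ be a flat $\cA$-module and $h:F\to\cH^1(\cR)$ an $\cA$-linear map.

\begin{prop} \label{prop_nilp}
Let $u_1,\dots,u_k\in H^1(Y,\cR)$ and $\omega_1,\dots,\omega_k\in\Gamma(Y,F)$ be such that $h(\omega_i)$ is the image of $u_i$ in $\cH^1(\cR)$. Suppose that every wedge product of $s$ of the $\omega_i$ vanishes in $\Lambda^sF$. If $k\geq n+s$, then
$$(k!)^{n+1}\,u_1\cdots u_k=0 .$$
\end{prop}

\begin{proof}
\emph{Step 1: a flat two-term complex.} Let $\delta:\cH^1(\cR)[-1]\to\cA[1]$ be the connecting map of $\tau_{\leq1}\cR$. Define $N$ by a triangle
$$\cA\to N\to F[-1]\xrightarrow{\delta h}\cA[1],$$
and complete $\mathrm{id}_\cA$ and $h$ to a map of triangles. This gives $\psi:N\to\tau_{\leq1}\cR\to\cR$. Since $h(\omega_i)$ comes from $u_i$, it is killed by $\delta$, so $\omega_i$ lifts to some $w_i\in H^1(Y,N)$. The difference $\psi(w_i)-u_i$ comes from $H^1(Y,\cA)$. After correcting $w_i$ we have $\psi(w_i)=u_i$.

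Resolve $N$ by flat modules in degrees at most $1$, and replace the term in degree $0$ by the cokernel of the preceding differential. This represents $N$ as a complex $[N^0\to N^1]$ with $N^1$ flat. Let $B\subset N^1$ be the image of the differential. The exact sequences
$$0\to B\to N^1\to F\to0,\qquad 0\to\cA\to N^0\to B\to0$$
show that $B$ and $N^0$ are flat.

\emph{Step 2: a subcomplex through which the product factors.} Let $L\subset F$ be the submodule generated by the $\omega_i$. Let $M\subset N$ be the subcomplex with $M^0=N^0$ and with $M^1$ the preimage of $L$. Since $N/M=(F/L)[-1]$, each $w_i$ lifts to $H^1(Y,M)$.

Let $Q$ be the image of the map $M^{\otimes k}\to N^{\otimes k}$ of ordinary tensor powers. The symmetric group $S_k$ acts on $Q$, with the Koszul signs. The product of the lifted classes is an element $w\in H^k(Y,Q)$. As $N$ is a bounded flat complex, $N^{\otimes k}$ is also the derived tensor power, so $\psi$ and multiplication define a morphism
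$$\Psi:Q\to N^{\otimes k}\to\cR,\qquad \Psi(w)=u_1\cdots u_k .$$
Commutativity of $\cR$ gives $\Psi\sigma=\Psi$ for all $\sigma\in S_k$. Thus $e=\sum_{\sigma\in S_k}\sigma$ satisfies $\Psi e=k!\,\Psi$.

\emph{Step 3: $e$ kills $\cH^j(Q)$ for $j\geq s$.} We check this on stalks, so that $\cA$ is now a ring. By Lazard's theorem $F$ is a filtered colimit of finite free modules $F_\alpha$. For large $\alpha$ the $\omega_i$ lift compatibly to $F_\alpha$, and their $s$-fold wedge products vanish there. Replacing $N^1$ by $N^1\times_FF_\alpha$ gives data of the same kind, and the formation of $L$, $M$ and $Q$ commutes with the colimit. So we may assume that $F$ is free.

Split $N^1=B\oplus F$ and put $N'=[N^0\to B]$. Then $N=N'\oplus F[-1]$ and $M=N'\oplus L[-1]$. Let $L^{(j)}$ be the image of $L^{\otimes j}$ in $F^{\otimes j}$. Since $N'$ has flat terms,
$$Q\cong\bigoplus_{S\subset\{1,\dots,k\}}N'^{\,\otimes(k-|S|)}\otimes L^{(|S|)}[-|S|].$$
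The inclusion $\cA\to N'$ is a quasi-isomorphism of bounded flat complexes. It therefore induces an $S_k$-equivariant quasi-isomorphism
$$\bigoplus_SL^{(|S|)}[-|S|]\longrightarrow Q,$$
whose source is the image of $(\cA\oplus L[-1])^{\otimes k}$ in $(\cA\oplus F[-1])^{\otimes k}$ and has zero differential.

Let $|S|=j\geq s$. On the summand indexed by $S$, the sum of the permutations of $S$ acts by antisymmetrization. The antisymmetrization map of $F^{\otimes j}$ factors through $\Lambda^jF$, so it kills $L^{(j)}$. Since $e$ is a left multiple of this sum, it kills the summand too.

\emph{Step 4: conclusion.} The hypercohomology spectral sequence gives $H^k(Y,Q)$ an $S_k$-invariant filtration whose graded pieces are subquotients of $H^a(Y,\cH^{k-a}(Q))$ for $0\leq a\leq n$. In this range $k-a\geq s$, so $e$ kills every graded piece by Step 3. Hence $e^{n+1}w=0$. Applying $\Psi$ gives $(k!)^{n+1}u_1\cdots u_k=0$.
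\end{proof}

\end{document}
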